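# Lattice trees at the upper critical dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of $n$-vertex, sufficiently spread-out lattice trees in $\mathbb Z^8$ is asymptotic to a constant times $\lambda^n n^{-5/2}(\log n)^{1/3}$. Their radius of gyration is asymptotic to a constant times $n^{1/4}(\log n)^{1/9}$, and their rescaled mass distribution converges to integrated super-Brownian excursion. The proof is an induction on $n$ and does not use the lace expansion.

## 1. Introduction

Let $\Omega=\{x\in\mathbb Z^d:0<\|x\|_\infty\le L\}$. A *lattice tree* is a finite tree with vertices in $\mathbb Z^d$ whose edges $\{x,y\}$ satisfy $x-y\in\Omega$. Let $t_n$ be the number of $n$-vertex lattice trees modulo translation, let $\lambda=\lim t_n^{1/n}$, and let $R_n$ be their root-mean-square radius of gyration. The susceptibility $\chi(p)=\sum_n n^2t_n(p/|\Omega|)^{n-1}$ has critical point $p_c=|\Omega|/\lambda$.

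**Previous results.** For $d>8$ and large $L$, Hara and Slade [12, 13] proved the mean-field laws $t_n\sim a\lambda^nn^{-5/2}$ and $R_n\sim a'n^{1/4}$. Derbez and Slade [7] proved convergence to Aldous's integrated super-Brownian excursion (ISE) [2]. Kawamoto and Sakai [17] found the first correction to $p_c$ as $L\to\infty$, and Duminil-Copin, Markar, Panis and Slade [8] recently obtained mean-field bounds without the lace expansion. The nearest-neighbour model is understood only in still higher dimensions [10]. All these arguments require the critical square diagram to converge, which restricts them to $d>8$.

For $d\le 8$, the known asymptotic estimates are general bounds. They include $\chi(p)\ge c(p_c-p)^{-1/2}$ [6] and, for the nearest-neighbour model, $ce^{-C\log^2n}\le t_n\lambda^{-n}\le Cn^{-(d-1)/d}$ [16, 19].

Field theory predicts that $8$ is the upper critical dimension [18, 21], with logarithmic corrections at $d=8$; see [9] for predictions and simulations. Such corrections have been proved for some other models, including weakly self-avoiding walk [4] and long-range percolation [15]. To my knowledge, even the powers $5/2$ and $1/4$ were unproved for lattice trees in $d=8$.

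**Theorem 1.** *Let $d=8$ and let $L$ be sufficiently large. There are $a_1,\dots,a_4\in(0,\infty)$, depending on $L$, such that as $n\to\infty$ and $p\uparrow p_c$,*
$$t_n\sim a_1\lambda^nn^{-5/2}(\log n)^{1/3},\qquad R_n\sim a_2n^{1/4}(\log n)^{1/9},$$
$$\chi(p)\sim a_3(p_c-p)^{-1/2}|\log(p_c-p)|^{1/3}.$$
*Take a uniform $n$-vertex lattice tree containing $0$, give each vertex mass $1/n$, and divide lengths by $a_4n^{1/4}(\log n)^{1/9}$. The resulting random probability measure converges in law to ISE.*

The exponents agree with the predictions $n^{-5/2+\varepsilon/12}$ and $n^{1/4+\varepsilon/36}$ in dimension $8-\varepsilon$ [18], on replacing $n^{\varepsilon/4}$ by $\log n$. We do not treat lattice animals or small $L$.

**Method.** Cutting a tree at the branch point of three random vertices gives three smaller trees conditioned to avoid one another. This is a lattice version of Aldous's recursion for the continuum random tree [3], which characterises that tree [1]. We follow the avoidance probability $\Gamma$, an excluded-volume factor $g$ and a diffusion constant $v$. With $\kappa=g/(12(2\pi v)^4)$, we prove that, up to summable errors,
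$$\frac{d\log\Gamma}{d\log n}=-3\kappa,\qquad \frac{d\log g}{d\log n}=-\frac\kappa2,\qquad\frac{d\log v}{d\log n}=\kappa .$$
Intersections are treated by inclusion–exclusion, as in [17], but only on the largest $O(\log\log n)$ scales. The smaller scales are absorbed into $\Gamma$ and $g$ by a quantitative ergodic theorem for local patterns (Proposition 6), which is the main new tool. Induction with running constants is familiar from [14].

## 2. Set-up

### 2.1 Cutting a tree

From now on $d=8$. Let $D$ be the uniform law on $\Omega$, with variance $v_0\asymp L^2$ per coordinate. Let $P_n$ be the uniform law on $n$-vertex trees, with one representative fixed in each translation class. *Marked* vertices $x_1,x_2,\dots$ are always independent and uniform.

Let $p_n$ be the law of $x_1-x_2$ and $p_n^{(3)}$ the law of $(x_1-x_3,x_2-x_3)$. We write $p(\cdot\,;E)$ for restriction to an event $E$. Put $w_0=1$, $p_0=\delta_0$, and for $n\geq1$ define $w_n$, $\hat T$ and $v_n$ by
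$$w_n=n^2t_n|\Omega|^{1-n},\qquad \hat T(k)=\frac1{|T|}\sum_{x\in T}e^{ik\cdot x},\qquad E_n|x_1-x_2|^2=8v_n\sqrt{\pi n/2}.$$
Then $\hat p_n=E_n|\hat T|^2\ge0$. Fourier integrals are normalised integrals over $[-\pi,\pi]^8$ unless stated otherwise.

Let $\mathbf n=(n_1,n_2,n_3)$ with $n_1,n_2\ge0$ and $n_3\ge1$. Under $P_{\mathbf n}$ take independent *pieces* $T_a\sim P_{n_a}$, each with two marked vertices $b_a$ (the *root*) and $x_a$. Take also independent steps $e_1,e_2\sim D$, and $e_3=0$. Put $Z_a=x_a-b_a$ and $X_a=Z_a+e_a$. If $n_a=0$, the piece is empty, $X_a=Z_a=0$, and $\mathbf n$ is called *degenerate*. Let $\mathsf A$ be the event that the trees $T_a-b_a+e_a$ are disjoint.

Given $(T,x_1,x_2,x_3)$, let $b_3$ be the median of the three marks. For $a=1,2$, let $T_a$ be the component of $T\setminus\{b_3\}$ containing $x_a$, which is empty if $x_a=b_3$. Let $T_3$ be the rest. This bijection shows that, under $P_n$, the marked tree seen from its median has law
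$$\sum_{n_1+n_2+n_3=n}\omega(\mathbf n)\,1_{\mathsf A}P_{\mathbf n},\qquad \omega(\mathbf n)=\frac{w_{n_1}w_{n_2}w_{n_3}}{nw_n}.\tag{1}$$

Let $\mathsf d_n(\mathbf n)$ be the probability on these triples proportional to $\prod_a(n_a\vee1)^{-1/2}$, with expectation $\langle\cdot\rangle_n$. Its normalising sum is $2\pi\sqrt n\,(1+O(n^{-1/2}))$. Put $\alpha_a=(n_a\vee1)/n$, $\alpha_*=\min_a\alpha_a$ and $n_*=n\alpha_*$. A *class* consists of the triples with $J_a\le n_a\vee1<2J_a$, for given powers of two $J_a$. Comparing sums with integrals gives:

- **(D1)** A class has probability at most $C\prod_a(J_a/n)^{1/2}$.
- **(D2)** We have $\mathsf d_n(n_a=i)\le C(ni)^{-1/2}$. The law of $n_a$ is within $O(n^{-1/2})$ in total variation of the law on $\{1,\dots,n-1\}$ proportional to $i^{-1/2}$.
- **(D3)** Outside an event of probability $O(n^{-1/2})$, $\alpha$ can be coupled within $C/n$ of a Dirichlet$(\frac12,\frac12,\frac12)$ vector.

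Let $\Phi(q)=\int_0^\infty te^{-t^2/2-qt}dt$, so that $\Phi'(0)=-\sqrt{\pi/2}$ and $\Phi(q)\le q^{-2}$. The densities $f_S(t)=S(2\pi t^3)^{-1/2}e^{-S^2/2t}$ satisfy $f_S*f_{S'}=f_{S+S'}$ and
$$(2\pi t)^{-1/2}\Phi(q\sqrt t)=\int_0^\infty f_S(t)e^{-qS}dS.\tag{2}$$
The Laplace transform of (2) at $y$ is $(\sqrt{2y}+q)^{-1}$. Differentiating in $y$ gives, for Dirichlet $\alpha$,
$$\Phi(q)=E\big[\Phi(q\sqrt{\alpha_1})\Phi(q\sqrt{\alpha_2})\big].\tag{3}$$

### 2.2 Patterns

Deleting the edges of the path $[x,y]$ splits $T$ into *bushes*. Let $\rho(x,y)$ be $|T|$ minus the size of a largest bush. For real $m\ge1$, the *$m$-pattern* at $x$ is the set
$$\pi_m(x)=\{y-x:y\in T,\ \rho(x,y)\le m\}.$$

**Lemma 2.**

1. *$\rho$ satisfies the triangle inequality.*
2. *Suppose a subtree $S$ is attached to the rest of $T$ only at $b$, and $x\in S$ has $\rho_S(x,b)>m$. Then $\pi_m(x)$ is the same in $S$ and in $T$.*
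3. *In (1), $\rho(x_1,x_2)\le n_1+n_2$. Given $(T,x_1,x_2)$, equality has probability at least $1-\rho(x_1,x_2)/n$.*

*Proof.* The number $\rho(x,y)$ is the minimum of $|T\setminus U|$ over subtrees $U$ containing no edge of $[x,y]$. Intersecting two minimisers proves part 1.

If $\rho_T(x,y)\le m$, intersect a minimiser with $S$. This shows that $y\in S$, since otherwise $\rho_S(x,b)\le m$, and that $\rho_S(x,y)\le m$. Conversely, suppose $\rho_S(x,y)\le m$. A largest bush in $S$ must contain $b$, since otherwise it has no edge of $[x,b]$. Adding $T\setminus S$ to this bush proves part 2.

Finally, $T_3$ is the bush of $[x_1,x_2]$ containing $x_3$, which gives part 3. ∎

Let $\mathsf A_m\supset\mathsf A$ be the event that the sets $e_a+\pi_m(b_a)$ are disjoint, with patterns computed in the pieces. Put
$$\gamma=|(T_1-b_1)\cap(T_2-b_2)|^{-1},\qquad\gamma_m=|\pi_m(b_1)\cap\pi_m(b_2)|^{-1},$$
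with $\gamma=1$ for degenerate triples. Let $\Gamma[m,j]$ and $g[m,j]$ be the means of $1_{\mathsf A_m}$ and $\gamma_m$ under $P_{(j,j,j)}$. Both decrease in $m$.

### 2.3 The induction hypotheses

The running quantities are
$$\Gamma_n=\langle P_{\mathbf n}(\mathsf A)\rangle_n,\quad g_n=\langle E_{\mathbf n}\gamma\rangle_n,\quad\bar v_n=\frac1n\sum_{i=0}^{n-1}v_i,\quad\kappa_n=\frac{g_n}{12(2\pi\bar v_n)^4}.\tag{4}$$
They depend only on trees with fewer than $n$ vertices. Note that $\Gamma_1=g_1=1$ and $\kappa_1\asymp L^{-8}$. Define $\phi_n,\mu_n,r_n$ by $\mu_1=\phi_1$ and
$$w_n=\frac{e^{\phi_n+9\kappa_n/2}}{\sqrt{2\pi n\Gamma_n}},\qquad \mu_n=\frac{\sum_{1\le i<n}i^{-1/2}\phi_i}{\sum_{1\le i<n}i^{1/2}},\qquad r_n=\phi_n-n\mu_n.\tag{5}$$

We fix parameters in the order $\delta,\theta,A,n_0,B,B',L$. The number $\delta\le10^{-5}$ is fixed in Section 5.2. The number $\theta\le\delta/2$ is small compared with the absolute exponent $c$ in Proposition 11. The other parameters are large.

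Constants $C$ never depend on $L$ or on tree sizes. Constants $C_A$ depend only on $\delta,\theta,A$. Exponents written $c$ or $O(1)$ are absolute. Set $N_0=e^L$ and
$$\Lambda_n=1+\tfrac92\kappa_1\log n,\quad\ell_n=\Lambda_n/\kappa_1,\quad\xi_n^2=v_0\Lambda_n^{2/9}\sqrt n,\quad u_n=n^2\xi_n^{-8},$$
$$\epsilon_n=n^{-\theta}+\ell_n^{-1-\theta}+L^{-2}\min(1,N_0/n)^\theta,\qquad\eta_n=n^{-\theta}+\ell_n^{-1/5}.$$
Then $\sum_k\epsilon_{2^k}\le C(\theta)$ and $\epsilon_n\le C(\theta)\eta_n$. For $i\le j$, the ratios $\epsilon_i/\epsilon_j$, $\eta_i/\eta_j$ and $\Lambda_j/\Lambda_i$ lie in $[1,(j/i)^\theta]$.

We shall prove the following for every $j\ge1$.

**(H1)** For $j/2\le i\le j$,
$$\Big|\log\frac{\Gamma_j}{\Gamma_i}+3\kappa_i\log\frac ji\Big|\le\epsilon_j,\qquad\Big|\log\frac{g_j}{g_i}+\frac{\kappa_i}2\log\frac ji\Big|\le\epsilon_j.$$

**(H2)** $|r_j|\le A\epsilon_j$ and $|v_j/\bar v_j-1-\kappa_j|\le A^2\epsilon_j$.

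**(H3)** Put $\mathcal K_k=E_{\mathbf j}[1_{\mathsf A}e^{ik\cdot(e_1-b_1-e_2+b_2)}\mid T_1,T_2]$. There is a characteristic function $\zeta_j$ of a law supported in $\{|z|\le6L\}$ such that, for all $k$ and all nondegenerate $\mathbf j$ with sum $j$,
$$\big\|\mathcal K_k/\Gamma_j-\zeta_j(k)\overline{\hat T_1(k)}\hat T_2(k)\big\|_{\mathbb L^2(P_{\mathbf j})}\le\ell_j^{-1/5}\alpha_*^{-\delta}.$$

**(H4)** $E_j|x_1-x_2|^q\le(q!)^2(B'\xi_j)^q$ for all integers $q\ge1$.

**(H5)** $\Gamma[\sqrt j,j]\le B\Gamma_j$ and $g[\sqrt j,j]\le Bg_j$.

**The case $j\le n_0$.** Embed a uniform labelled tree using independent $D$-steps. The embedding is injective with probability $1-O(j^2L^{-8})$. Conditioning on injectivity gives $P_j$, and $w_j$ is $j^j/j!$ times this probability. In the labelled tree, two marks are at distance at least $r$ with probability $\prod_{i=1}^r(1-i/j)$ [20].

Thus, as $L\to\infty$, we have $\Gamma_j,g_j\to1$ and $\kappa_j\to0$, while $r_j$ and $v_j/\bar v_j-1$ have limits that are $O(j^{-1/2})$. Also $P_{\mathbf j}(\mathsf A^c)=O(j^2L^{-8})$ and $|x_1-x_2|\le3Lj$. So the hypotheses hold for $j\le n_0$, with $\zeta_j=\hat D^2$, provided $A$ exceeds an absolute constant and $B,B',L$ are large.

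## 3. Consequences of the hypotheses

**Lemma 3.** *Assume (H1) for $j\le N$ and (H2) for $j<N$. For $j\le N$, with constants $C_A$,*
$$\kappa_j\asymp\ell_j^{-1},\quad\Gamma_j\asymp\Lambda_j^{-2/3},\quad g_j\asymp\Lambda_j^{-1/9},\quad\bar v_j\asymp v_0\Lambda_j^{2/9}.\tag{6}$$
*For $i<j\le N$, the logarithms of these four quantities change by at most $C_A\eta_i(1+\log(j/i))$ between $i$ and $j$, and*
$$|\phi_i-i\mu_j|\le4A\epsilon_i.\tag{7}$$

*Proof.* We have $\bar v_{i+1}/\bar v_i=1+(v_i/\bar v_i-1)/(i+1)\ge\frac12$. Let $j/2\le i\le j$. The hypotheses first give $\log(\kappa_j/\kappa_i)\le C_A\epsilon_j$, hence $\kappa_j\le C_A\kappa_1$. They then give $\kappa_j/\kappa_i=1+O(\kappa_i+\epsilon_j)$ and
$$\log\frac{\bar v_j}{\bar v_i}=\kappa_i\log\frac ji+O(\epsilon_j+\kappa_i^2),\qquad\frac1{\kappa_j}=e^{O(\epsilon_j)}\Big(\frac1{\kappa_i}+\frac92\log\frac ji+O(\kappa_i)\Big).\tag{8}$$
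Iterating along powers of two gives $\kappa_j\asymp1/\ell_j$. Consequently the logarithms of
$$\Gamma_j\kappa_j^{-2/3},\qquad g_j\kappa_j^{-1/9},\qquad\bar v_j\kappa_j^{2/9}\tag{9}$$
change by $O(\epsilon_j)$ on $[j/2,j]$. This proves everything except (7), which follows from $\mu_{i+1}-\mu_i=i^{-1/2}r_i/\sum_{l\le i}l^{1/2}$. ∎

**Until Section 7, we fix $n>n_0$ and assume the hypotheses for all $j<n$.** Write $\ell=\ell_n$ and $\Lambda=\Lambda_n$. Sections 3 and 4 concern sizes below $n$ and do not use (H5).

By (5) and Lemma 3, the ratio $\mathsf R=\Gamma_j\omega(\mathbf j)/\mathsf d_j(\mathbf j)$ satisfies
$$\mathsf R\le C_A,\qquad|\mathsf R-1|\le C_A\eta_{j_*}(1+\log(j/j_*))\le C_A\eta_j\alpha_*^{-\delta}.\tag{10}$$
With (H3), this gives, in $\mathbb L^2(P_{\mathbf j})$,
$$\omega(\mathbf j)\mathcal K_k=\mathsf d_j(\mathbf j)\big[\zeta_j\overline{\hat T_1}\hat T_2+O(\eta_j\alpha_*^{-\delta})\big].\tag{11}$$
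Since $T_1$ and $T_2$ are independent, (1) and Cauchy–Schwarz imply
$$\hat p_j=\big\langle\zeta_j\hat p_{j_1}\hat p_{j_2}+O(\eta_j\alpha_*^{-\delta})(\hat p_{j_1}\hat p_{j_2})^{1/2}\big\rangle_j.\tag{12}$$
Degenerate triples fit into the error term, because for them $\eta_j\alpha_*^{-\delta}\ge j^{\delta/2}\ge\Lambda_j$.

**Lemma 4.** $|\hat p_j(k)-\Phi(\frac12v_j\sqrt j|k|^2)|\le C\eta_j^{1/4}(\xi_j|k|)^3$.

*Proof.* Put $z=\xi_j|k|$, and let $d_j$ be the supremum of the left side divided by $z^3$. By lattice symmetry and (H4), the left side is at most $Cz^4$. This settles $z\le\eta_j^{1/4}$ and shows that $d_j\le C$.

By (12), $\hat p_j=\langle\hat p_{j_1}\hat p_{j_2}\rangle_j+O(\eta_j(1+z^2))$. The comparison functions satisfy the same relation, by (3), (D3), (H2) and Lemma 3. Subtracting gives
$$d_j\le2\langle\alpha_1^{3/4}d_{j_1}\rangle_j+C\eta_j^{1/4}.$$
Since $2\langle\alpha_1^{3/4-\theta}\rangle_j\to2/(\frac52-2\theta)<1$, induction on $j$ finishes the proof. ∎

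For $k\in[-\pi,\pi]^8\setminus\{0\}$ put
$$j_k=\min\{j\ge1:\xi_j|k|\ge1\},\qquad\psi_j(k)=\min(1,j_k/j),\qquad s=1-4\delta.$$

**Lemma 5.** $\hat p_j\le C\psi_j^s$.

*Proof.* We prove $\hat p_j(k)\le\min(1,(J/j)^s)$ by induction on $j$, for some $J\le Cj_k$. By (12) and (D1), the bound for smaller sizes gives
$$\hat p_j\le CJ/j+C\eta_j(J/j)^s,$$
since $s/2+\delta<\frac12$. This advances the induction for $j\ge C_2J$, where $C_2$ does not depend on $J$. It remains to choose $J$ so that $\hat p_j\le1/C_2$ on $[J,C_2J]$.

If $j_k\ge C_3$, take $J=C_1j_k$. On this interval $C_1^{1/4}\le\xi_j|k|\le2(C_1C_2)^{1/3}$, so Lemma 4 suffices if $C_1$, then $C_3$, then $L$ are large.

If $j_k<C_3$, then $|k|\ge1/(CL)$. Hence $|\hat D(k)|$ is bounded away from $1$, uniformly in $L$. The comparison with labelled trees in Section 2.3 lets us take $J$ to be a large constant. ∎

### Crude bounds

The set $\{k:j_k>i\}$ has measure at most $Cu_ii^{-2}$, and
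$$J^{1/2}\psi_J^{3/4}\le j_k^{1/2}\min(J/j_k,j_k/J)^{1/4}.$$
Take four numbers $J\ge1$, with maximum $J^+$ and minimum $J^-$. Summing over dyadic values of $j_k$ gives
$$\int\prod J^{1/2}\psi_J^{3/4}\le Cu_{J^+}(J^-/J^+)^{1/5}+C\prod J^{-1/4}.\tag{13}$$
The last term comes from $j_k=1$.

Now decompose two independent trees of sizes $j,j'$ by (1). Drop the indicators of avoidance and use $\omega\le C\Lambda^{2/3}\mathsf d$. For any $e\in\mathbb Z^8$ and any pair of classes,
$$jj'P(x_2-x_1=x_2'-x_1'+e,\text{ classes})\le C\Lambda^{4/3}\Big(\frac{J_3J_3'}{jj'}\Big)^{1/2}\Big[u_{J^+}\Big(\frac{J^-}{J^+}\Big)^{1/5}+\prod J^{-1/4}\Big],\tag{14}$$
where the bracket refers to $J_1,J_2,J_1',J_2'$. We also have
$$\|p_j\|_2\le C\ell^{3/2}j^{-1},\qquad\|p_j^{(3)}\|_2\le C\ell^5j^{-2},\qquad P_j(\rho(x_1,x_2)\le m)\le C\ell m/j.\tag{15}$$
The first bound follows by summing (14). For the second, drop $1_{\mathsf A}$ in (1) and use Plancherel. Take the $2$-norm of $\hat p$ for the largest piece and $\|\hat p_i\|_4\le C(i\vee1)^{-1/2}$ for the other two, and sum using (D1). The third follows from Lemma 2(3) and (D1).

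## 4. An ergodic theorem for patterns

Let $\nu$ be the law of $\pi_m(x_1)$ under $P_{n-1}$. Write $\Gamma^{(m)}=\Gamma[m,n-1]$ and $g^{(m)}=g[m,n-1]$.

**Proposition 6.** *Let $U$ be a unitary representation of $\mathbb Z^8$ on a Hilbert space, and let $f$ map patterns into its unit ball. For $N<n$,*
$$\Big(E_N\Big\|\frac1N\sum_{x\in T}U_x\big(f(\pi_m(x))-\nu f\big)\Big\|^2\Big)^{1/2}\le C(\ell^3m/N)^{1/28}.$$

*Proof.* By the spectral theorem, we may assume that $U_x$ is multiplication by $e^{ik\cdot x}$ on an $\mathbb L^2$ space, where $k$ is a measurable function. Put $\bar m=\ell^3m$. For any $f$ bounded by $2$, define
$$Y=\frac1{|T|}\sum_{x\in T}U_xf(\pi_m(x)),\qquad y_j^2=E_j\|Y\|^2,\qquad\bar Y_j=E_j[\overline{\hat T}\,Y],$$
with $y_0=0$ and $\bar Y_0=0$.

Then $y_j^2=E_j(U_{x_1-x_2}f(\pi_m(x_1)),f(\pi_m(x_2)))$. Apply (1). By Lemma 2(2) and (15), the triple is nondegenerate and the two patterns can be computed in their pieces, except on an event of probability at most
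$$C\ell\langle\min(1,\ell m/j_1)\rangle_j\le C(\bar m/j)^{1/2}.$$
Using (11) for each $k$, and then Cauchy–Schwarz, we obtain
$$y_j^2\le\big\langle\|\bar Y_{j_1}\|\|\bar Y_{j_2}\|+C\eta_j\alpha_*^{-\delta}y_{j_1}y_{j_2}\big\rangle_j+C(\bar m/j)^{1/2}.\tag{16}$$
For $j\ge\bar m$, the number $\eta_j$ is as small as we wish when $L$ is large.

*Step 1: trivial $U$.* Put $c_1=0$ and $c_j=\sum_{1\le i<j}i^{-1/2}\bar Y_i/\sum_{1\le i<j}i^{-1/2}$. We claim that, for suitable constants $2\le H'\le H$,
$$\|\bar Y_j-c_j\|\le H'(\bar m/j)^{1/4},\qquad E_j\|Y-c_j\|^2\le H^2(\bar m/j)^{1/2}.$$
This is trivial for $j\le\bar m$. Assume it below $j$. Since $\|c_{i+1}-c_i\|\le\|\bar Y_i-c_i\|/i$, we have $\|c_i-c_j\|\le5H'(\bar m/i)^{1/4}$ for $i<j$.

Apply (16) to $f-c_j$. This bounds the second quantity by $C(H'^2+\eta_jH^2)(\bar m/j)^{1/2}$. The same decomposition with one factor $f-c_j$, together with (D2), bounds the first by $C(1+\eta_jH)(\bar m/j)^{1/4}$. Choosing $H'$, then $H$, then $L$ large proves the claim. Comparing $c_j$ with $c_{n-1}$ now gives
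$$E_j\|Y-\nu f\|^2\le C(\bar m/j)^{1/2}.$$

For general $U$, replace $f$ by $f-\nu f$. We may assume $t=N/\bar m\ge1$. Let $J=\lceil Nt^{-1/7}\rceil$ and split the Hilbert space into two spectral bands.

*Step 2: the band $\xi_J|k|\ge1$.* Lemma 5 gives $\|\bar Y_i\|\le C(J/i)^{1/8}y_i$. If $y_i\le H(J/i)^{1/4}$ for $i<j$, then (16) gives
$$y_j^2\le CH^2(J/j)^{3/4}+C(\eta_jH^2+1)(J/j)^{1/2}.$$
This advances the bound when $j/J$ and $H$ are large. For the remaining $j$ it is trivial after increasing $H$. Hence $y_N\le Ct^{-1/28}$.

*Step 3: the band $\xi_J|k|<1$.* Step 1 and the inequality $|e^{ik\cdot(x-x')}-1|\le|k||x-x'|$ give
$$y_j\le C(\bar m/j)^{1/4}+C(j/J)^{1/4}\qquad(j\le J).$$
Put $M=\sqrt{\bar mJ}$ and $\beta=(\bar m/J)^{1/8}$. For $j\le M$ and large $H$, it follows that
$$y_j\le C\beta(M/j)^{1/4}+H\beta(j/M)^{1/8}.$$
If this holds below some $j>M$, then (16) and $\|\bar Y_i\|\le y_i$ give
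$$y_j^2\le H^2\beta^2(j/M)^{1/4}\big(4^{-1/8}+C\eta_j+C/H\big),$$
because $\alpha_1\alpha_2\le\frac14$. The last factor is less than $1$, so the bound holds for all $j$. Thus $y_N\le C\beta(N/M)^{1/8}\le Ct^{-1/28}$. ∎

To *decouple* a piece means to replace the $m$-patterns at its two marks by independent samples from $\nu$, leaving its displacement $Z$ unchanged. After all pieces are decoupled, $\mathsf A_m$ has probability $\Gamma^{(m)}$. Moreover $(1_{\mathsf A_m},e_1,e_2)$ is then independent of the $Z_a$.

**Lemma 7.** *Suppose all pieces have sizes in $[M,n)$, and put $\tau=(\ell^3m/M)^{1/28}$. Decoupling has the following effects.*

*(a) It changes $P_{\mathbf j}(\mathsf A_m,X_1-X_2=\cdot)$ by at most $C\tau\ell^2/M$ in $2$-norm, and by at most $C(\tau\ell^3n/M)^{1/3}$ in $1$-norm.*

*(b) It changes $P_{\mathbf j}(\mathsf A_m,(X_1-X_3,X_2-X_3)=\cdot)$ by at most $C\tau\ell^3/M^2$ in $2$-norm.*

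*(c) Arrange four independent pieces in a cycle. At each junction let $W_a\in[0,1]$ be a function of the two adjacent patterns. For any $h_a$ and $z$, decoupling changes*
$$E\Big[\prod_{a=1}^4W_ae^{ih_a\cdot Z_a};\ \sum_aZ_a=z\Big]$$
*by at most $C\tau\ell^3/M^2$.*

*Proof.* Taking inner products in Proposition 6 gives, for one piece,
$$\big|E(U_Zf(\pi_m(x)),f'(\pi_m(b)))-E(U_Z\nu f,\nu f')\big|\le C\tau\sup\|f\|\sup\|f'\|.\tag{17}$$
We decouple one piece at a time.

For (a) and (b), take $f'$ to be an arbitrary constant unit vector. Let $f(\pi)$ be the law of the other relevant displacements, restricted to $\mathsf A_m$, given that this piece has root pattern $\pi$. The displacement of this piece acts on $f(\pi)$ by translation, or trivially. Dropping $\mathsf A_m$ and using (15) bounds $\|f(\pi)\|_2$ by $C\ell^2/M$ in (a) and by $C\ell^3/M^2$ in (b).

For the $1$-norm in (a), use Cauchy–Schwarz on a ball of radius $r\xi_n$ and Chebyshev outside it. This gives $C\tau\ell^3(n/M)r^4+Cr^{-2}$, and we optimise over $r$.

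For (c), condition on the opposite piece. Let $f(\pi)\in\mathbb L^2(\mathbb Z^8)$ be the displacement law of one neighbouring piece, weighted by its phase and its two junction weights. Define $f'$ likewise from the other neighbour, reflected, conjugated and shifted by $z$. Both have norm at most $C\ell^{3/2}/M$. Apply (17) with $U$ equal to translation times a character. ∎

## 5. The interaction of large trees

In this section $n>N_0$, so $\ell\le C(\log n)^8$. Write $\Gamma,g,\bar v,\kappa$ for the values at $n-1$, and $u=u_n$. By (6),
$$gu\asymp\kappa\asymp\ell^{-1},\qquad u\le C\ell^{-8/9},\qquad u^2\le C\Gamma\ell^{-10/9},\qquad\Gamma\le Cg.\tag{18}$$
The third inequality allows us to bound second-order terms without retaining their avoidance weights.

A *scale* is a number $n\ell^{-K}$ with $K$ fixed. A number is *large* if it lies between some scale and $n-1$. We write $m'\lll m$ when $m'$ is a scale whose exponent is sufficiently large in terms of those chosen earlier. These choices depend only on the explicit exponents in (13)–(15) and Lemma 7, and therefore not on $\delta$. Only finitely many scales are used. *Negligible* means $O(\ell^{-10})$.

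### 5.1 One intersection

Take independent trees of large sizes $j,j'$, each with three marks. Let $m$ be large and $m_0\lll\min(m,j,j')$. Let $W\in[0,1]$ be a function of the $m_0$-patterns at $x_1,x_1'$, and $W'\in[0,1]$ a function of those at $x_2,x_2'$. Denote their $\nu\otimes\nu$ means by $\bar W,\bar W'$. For $|e|\le6L$ and $|h|,|h'|\le1/\xi_n$, put
$$I=jj'E\Big[WW'e^{ih\cdot(x_3-x_1)+ih'\cdot(x_3'-x_1')};\ x_2-x_1=x_2'-x_1'+e,\ \rho(x_1,x_2)\vee\rho(x_1',x_2')>m\Big].$$

**Lemma 8.** $|I|\le C\bar W\bar W'u\log\ell+O(\ell^{-10})$.

*Proof.* Decompose both trees by (1). Lemma 2(3) forces $J^+\ge m/4$. Choose $M\lll\min(m,j,j')$, and then $m_0\lll M$. By (14), the terms with a piece smaller than $M$ are negligible.

We may compute the four patterns in their pieces. Indeed, the exceptional event of Lemma 2(2) has probability at most $C\ell m_0/M$ in one piece. Given that piece, the spatial constraint has probability at most $C\ell^3/M^2$, by (15). The total cost is negligible.

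Consider the expression obtained by replacing both avoidance events by $\mathsf A_{m_0}$. Condition on the steps and the two third pieces, and apply Lemma 7(c). Then decouple the third pieces by the scalar case of (17). Up to a negligible total error, the term with sizes $\mathbf j,\mathbf j'$ becomes
$$jj'\omega(\mathbf j)\omega(\mathbf j')(\Gamma^{(m_0)})^2\,\bar W\bar W'\,\hat p_{j_3}(h)\hat p_{j_3'}(h')\int\hat p_{j_1}(k+h)\hat p_{j_2}(k)\hat p_{j_1'}(k-h')\hat p_{j_2'}(k).\tag{19}$$
Here we dropped a phase $1+O(L|k|+L/\xi_n)$ due to the steps. By Lemma 5, this changes the integral by at most $C\ell^{O(1)}M^{-9/4}$. The shifts by $h,h'$ change each $\psi_i$ by only a bounded factor.

For $h=h'=0$, the replacement gives an upper bound on $|I|$. By (H5) and (10), $\omega\Gamma^{(m_0)}\le C\mathsf d$. Summing (13) over the classes with $m/4\le J^+\le n$ proves the lemma. ∎

Place pieces as in the definition of $\mathsf A$, or of $\gamma$. A *contact* is a common vertex of a specified pair of pieces. It is *$m$-far* if its $\rho$-distance from the root exceeds $m$ in at least one of the two. Let $\mathcal F$ be the set of $m$-far contacts. Then
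$$1_{\mathsf A_m\setminus\mathsf A}\le1_{\mathsf A_{m_0}}|\mathcal F|,\qquad0\le\gamma_m-\gamma\le\gamma_{m_0}|\mathcal F|.$$
Condition on the steps and the remaining piece, and apply Lemma 8, Proposition 6 and (H5). For large $m$ and large piece sizes,
$$P_{\mathbf j}(\mathsf A_m\setminus\mathsf A)\le C\Gamma u\log\ell,\qquad E_{\mathbf j}(\gamma_m-\gamma)\le Cgu\log\ell.\tag{20}$$

When $m\lll j_*$, the means of $1_{\mathsf A_m}$ and $\gamma_m$ differ negligibly from $\Gamma^{(m)}$ and $g^{(m)}$. Average (20) over $\mathbf j$, and apply it also to three pieces of size $n-1$. We obtain, for large $m$, and for $j$ large or equal to $n$,
$$\Gamma^{(m)}/\Gamma,\ \ \Gamma_j/\Gamma,\ \ g^{(m)}/g,\ \ g_j/g\ =\ 1+O(u\log\ell).\tag{21}$$

For real $i>0$ put $\varphi_i(k)=\Phi(\frac12\bar v\sqrt i|k|^2)$. With $\mathbf j/j$ and $\mathbf j'/j'$ independent Dirichlet vectors, let $\mathsf F$ be the event $(j_1+j_2)\vee(j_1'+j_2')>m$, and define
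$$I^0=jj'E\Big[1_{\mathsf F}\,\varphi_{j_3}(h)\varphi_{j_3'}(h')\int_{\mathbb R^8}\varphi_{j_1}(k+h)\varphi_{j_2}(k)\varphi_{j_1'}(k-h')\varphi_{j_2'}(k)\frac{dk}{(2\pi)^8}\Big].$$
The calculation giving (13) shows that $I^0\le Cu\log\ell$.

**Lemma 9.** *If $m\le\ell^{-13}\min(j,j')$, then*
$$I=\bar W\bar W'\big(I^0+O(u\ell^{-c})\big)+O(u^2\ell^{1/30}).$$

*Proof.* By Lemma 2(3) and (15), replacing the condition on $\rho$ by $\mathsf F$ has negligible cost. We then proceed as in Lemma 8. By (13), the classes with $J^+>\ell^{1/100}J^-$ contribute $O(\bar W\bar W'u\ell^{-c})$, plus a negligible error.

In the remaining classes we must bound the cost of replacing $\mathsf A$ by $\mathsf A_{m_0}$. Drop $W$, $W'$ and the phases. For fixed sizes, the cost at the first tree is at most $\sum_z\Delta(z)q(z-e)$, where
$$\Delta(z)=P_{\mathbf j}(\mathsf A_{m_0}\setminus\mathsf A,\,X_2-X_1=z),\qquad q(z)=P_{\mathbf j'}(\mathsf A_{m_0},\,X_2-X_1=z).$$
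By (20) and (15), $\|\Delta\|_1\le C\Gamma u\log\ell$ and $\|\Delta\|_2\le C\ell^2/J^-$. Decouple $q$ by Lemma 7(a), and split its Fourier transform at $j_k=J^-\ell^{-20}$. Lemma 5 gives $q=q_1+q_2$, with
$$\|q_1\|_\infty\le C\Gamma u\ell^{160\delta}(J^-)^{-2},\qquad\|q_2\|_2\le C\ell^{-10}/J^-.$$
The cost is therefore at most $C\Gamma^2u^2\ell^{160\delta}(\log\ell)(J^-)^{-2}$. The sum of $jj'\omega(\mathbf j)\omega(\mathbf j')$ over a pair of classes is at most $C\Gamma^{-2}(J^+)^2$, and there are $O(\log^6\ell)$ pairs. The total is $O(u^2\ell^{1/30})$. The second tree is treated in the same way.

It remains to evaluate (19). By (10) and (21), $\omega\Gamma^{(m_0)}=(1+O(\ell^{-1/6}))\mathsf d$. For large $i$, Lemmas 3–5 give $|\hat p_i-\varphi_i|\le C\min(\ell^{-c},\psi_i^s)$. After reducing $c$, this is at most $C\ell^{-c}\psi_i^{3/4}$. Thus (13) permits replacing each $\hat p_i$ by $\varphi_i$.

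Replacing sums by integrals and the torus by $\mathbb R^8$ costs a negative power of $n$. The discarded classes contribute $O(u\ell^{-c})$ to $I^0$, again by the calculation giving (13). ∎

### 5.2 Two intersections

Choose scales
$$m_2\lll m_1\lll m_0\lll m_*\lll n\ell^{-20}.$$
Their exponents are absolute constants. **We now fix $\delta$ so that $(n/m_2)^{8\delta}\le\ell^{1/100}$.** For the rest of Section 5, $m$ is uniform on $[m_*,2m_*]$. Expectations, including $\Gamma^{(m)}$ and $g^{(m)}$, are also averaged over $m$.

Call $z\in\mathcal F$ *simple* if every $m_0$-far contact belongs to the same pair of pieces as $z$, is $m$-far, and is within $\rho$-distance $m_0$ of $z$ in both pieces.

**Lemma 10.** *If the piece sizes lie in $[n\ell^{-20},n)$, the expected number of nonsimple $z\in\mathcal F$ is $O(u^2\ell^{1/30})$.*

*Proof.* We begin with three estimates.

*Separated triples.* Let $E$ be the event that the three marks of a tree of size $j\in[n\ell^{-20},n)$ have pairwise $\rho$-distances exceeding $m_2$. Then
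$$j^2\|p_j^{(3)}(\cdot\,;E)\|_2\le Cu\ell^{1/100}.\tag{22}$$
Indeed, on $E$ at least two of the three marked branches at the median have more than $m_2/2$ vertices. By symmetry we may assume $j_1,j_2>m_2/2$ in (1).

Choose $m'\lll M\lll m_2$. If $j_3\ge M$, bound $1_{\mathsf A}$ by $1_{\mathsf A_{m'}}$, apply Lemma 7(b), and use $\omega\Gamma^{(m')}\le C\mathsf d$. Relabel the class so that $J_1\ge J_2\ge J_3$. Apply Plancherel and Young's inequality with
$$(1/r_1,1/r_2,1/r_3)=(\tfrac12-4\delta,\tfrac38+4\delta,\tfrac18).$$
Since $sr_a>2$, we have $\|\psi_J^s\|_{r_a}\le C(uJ^{-2})^{1/r_a}$ for large $J$. The class therefore contributes at most
$$Cuj^{-2}(J_1/J_2)^{8\delta}(J_3/J_2)^{1/4}.$$
If $j_3<M$, drop $1_{\mathsf A}$ instead. This loses at most a factor $C\ell^2$, which $(M/m_2)^{1/4}$ absorbs. Summing proves (22).

*Separated pairs.* The function $p_j^{\rm far}=p_j(\cdot\,;\rho>m_1)$ satisfies
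$$j^2\|p_j^{\rm far}\|_2^2\le Cu\log\ell,\qquad j\|p_j^{\rm far}\|_3\le C\ell m_1^{-1/3}.\tag{23}$$
The first bound is Lemma 8 with $W=W'=1$. For the second, drop $1_{\mathsf A}$ in (1) and keep the condition $j_1+j_2>m_1$. The Fourier transform of this majorant is at most $C\ell j^{-1}j_k\min(1,j_k/m_1)^{2/5}$ in absolute value. Hausdorff–Young gives the claim.

*Mismatches.* For a pair of pieces, a *mismatch* is a root and a contact, or two contacts, whose $\rho$-distance exceeds $m_0$ in one piece and is at most $m_1$ in the other. We claim that the expected number of $z\in\mathcal F$ is negligible if we require either a mismatch involving a root, in any pair, or a mismatch involving $z$.

By Lemma 2(3) and (14), a mismatch involving a root has probability at most $C\ell^{O(1)}(m_1/m_0)^{1/6}$, for any offset between the roots. By (15), the number of contacts has second moment at most $C\ell^{10}$. Cauchy–Schwarz proves the first case. The second follows in the same way after exchanging the roles of the two roots and the two vertices forming $z$, all of which are summed uniformly.

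Now a nonsimple $z$ has an $m_0$-far contact $z'$ of one of three types.

1. *The contact $z'$ belongs to the same pair and is within $m_0$ of $z$ in both pieces, but is not $m$-far.* The larger root distance of $z$ then lies in $(m,m+m_0]$. Averaging over $m$ bounds the expected count by $C\ell^3m_0/m_*$.

2. *It belongs to the same pair and is not within $m_0$ of $z$ in both pieces.* Excluding mismatches, the root, $z$ and $z'$ are pairwise more than $m_1$ apart in both pieces. Cauchy–Schwarz and (22) give $Cu^2\ell^{1/50}$.

3. *It belongs to another pair.* The two pairs share a piece, say of size $j$. Excluding mismatches, all four root distances exceed $m_1$. If $\rho(z,z')>m_2$ in the shared piece, (22) and (23) give $Cu^2\ell^{1/100}\log\ell$. Otherwise, interpolation in (15) bounds the $3/2$-norm of the restricted $p_j^{(3)}$ by $C\ell^{O(1)}(m_2/j)^{1/3}j^{-4/3}$. Hölder and (23) then bound the count by $C\ell^{O(1)}(nm_2/m_1^2)^{1/3}$, which is negligible. ∎

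### 5.3 The first-order formula

Let $G$ be standard normal, and let $\beta_a\sim\mathrm{Beta}(a,4-a)$ be independent of $G$.

**Proposition 11.** *There is a function $\vartheta:(0,\infty)\to[0,1]$, equal to $0$ below $m_*$ and to $1$ above $4m_*$, with the following property. Define*
$$\Theta_N(Q)=\sum_{a=2,1,1}\int_0^1\frac{dt}t\,\vartheta(tN)\sqrt{1-t}\;\Phi(Q\sqrt{1-t})\,Ee^{-Q\sqrt t\,|G|\beta_a(1-\beta_a)}.$$
*For $n/2\le N\le n$, $|h|\le1/\xi_n$ and $Q=\frac12\bar v\sqrt N|h|^2$,*
$$\big\langle E[1_{\mathsf A_m\setminus\mathsf A}e^{ih\cdot(X_1-X_2)}]\big\rangle_N=\Gamma\kappa\big(\Theta_N(Q)+O(\ell^{-c})\big),\tag{24}$$
$$\big\langle E[\gamma_m-\gamma]\big\rangle_N=\tfrac16g\kappa\big(\Theta_N(0)+O(\ell^{-c})\big).\tag{25}$$

*Proof.* Triples with a piece smaller than $n\ell^{-20}$ are negligible. For a contact $z$, let $b(z)$ be the size of the intersection of its two $m_0$-patterns. If $z$ is simple, the triangle inequality gives $b(z)=|\mathcal F|$, and $1_{\mathsf A_m}=1_{\mathsf A_{m_0}}$. Hence, up to an error bounded by the number of nonsimple contacts,
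$$1_{\mathsf A_m\setminus\mathsf A}=\sum_{z\in\mathcal F}\frac{1_{\mathsf A_m}}{|\mathcal F|}\quad\text{equals}\quad\sum_{z\in\mathcal F}\frac{1_{\mathsf A_{m_0}}}{b(z)}.$$
In the same sense, $\gamma_m-\gamma=|\mathcal F|\gamma_m\gamma$ equals
$$\sum_{z\in\mathcal F}\frac1{b(0)(b(0)+b(z))}.$$
In expectation we can symmetrise between $0$ and $z$. The summand then becomes $1/(2b(0)b(z))$.

Apply Lemma 9 to each pair, conditionally on the steps and the remaining piece. Decouple that piece by (17), and use (21) and Lemma 4. By Lemma 10 and (18), all errors have the asserted size. The main term in (25) is $\frac12g^2\langle I^0\rangle_N$, at $h=h'=0$. In (24) it is $\Gamma g$ times the average of a sum over three pairs:

- the pair $12$ contributes $I^0$ at $(h,-h)$;
- the pair $13$ contributes $\varphi_{n_2}(h)I^0$ at $(h,0)$;
- the pair $23$ contributes symmetrically.

We evaluate these averages with continuous Dirichlet sizes, at negligible cost. There are seven pieces of total size $N$. Each has weight $(2\pi\cdot\text{size})^{-1/2}$, and the normalisation is $(N/2\pi)^{-1/2}$. Four pieces form a loop, of total size $J=tN$. By (3), the other three and the normalisation give $\sqrt{1-t}\,\Phi(Q\sqrt{1-t})$.

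Use (2) for the four loop pieces, and let $S$ be the sum of the four parameters. The shift by $h$ affects $a$ of the pieces, where $a=2,1,1$ for the three pairs. Without the cutoff $\mathsf F$, the Gaussian integral in $k$ gives
$$g\int_0^\infty\frac{S^3}6f_S(J)(2\pi\bar vS)^{-4}\,Ee^{-\frac12\bar v|h|^2S\beta_a(1-\beta_a)}\,dS=\frac\kappa J\,Ee^{-Q\sqrt t\,|G|\beta_a(1-\beta_a)}.$$
Let $\vartheta(J)$ be the proportion of this weight, at $h=0$ and averaged over $m$, that satisfies $\mathsf F$. It does not depend on $N$ or $a$. The cutoff matters only for $J\le4m_*$, where the exponential has mean $1-O(\sqrt{m_*/n})$. This proves both formulas. ∎

We have $E|G|=\sqrt{2/\pi}$ and $\sum_{a=2,1,1}E\beta_a(1-\beta_a)=\frac12$. Consequently, up to negligible errors,
$$\Theta_N(0)-\Theta_{N'}(0)=3\log(N/N'),\tag{26}$$
$$-\sqrt{\tfrac2\pi}\,\Theta_N'(0)-\Theta_N(0)=\int_0^1\Big[3(1-t)-3\sqrt{1-t}+\frac{\sqrt{t(1-t)}}\pi\Big]\frac{dt}t=\frac72-6\log2.\tag{27}$$
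Also $\Theta_N$ and $\Theta_N''$ are $O(\log\ell)$.

## 6. Advancing the induction

We prove the hypotheses at $n$ in the order (H1), (H3), (H2), (H4), (H5).

### (H1) and (H3) for $n\le N_0$

Here $\Lambda\le2$. Bound $P(\mathsf A^c)$ by the expected number of contacts, and $E(1-\gamma)$ by the expected number of nonzero contacts. In either case, the Fourier integrals behind (14) contain at least one factor $\hat D$. Since $\int|\hat D|\le|\Omega|^{-1/2}$, the last term of (13) gains a factor $L^{-4}$. Both quantities are therefore at most
$$C(L^{-8}\log n+L^{-4})\le CL^{-4}.$$
This gives (H1), because $\epsilon_n\ge L^{-2}$. It also gives (H3) with $\zeta_n=\hat D^2$, because the left side of (H3) is at most $CL^{-2}\le\ell^{-1/5}$.

### (H1) and (H3) for $n>N_0$

By Propositions 6 and 11, for $n/2\le N\le n$,
$$\Gamma_N=\Gamma^{(m)}-\Gamma\kappa(\Theta_N(0)+O(\ell^{-c})),\qquad g_N=g^{(m)}-\tfrac16g\kappa(\Theta_N(0)+O(\ell^{-c})).\tag{28}$$
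Subtract the formulas for two values of $N$, and use (26), (21) and Lemma 3. This gives (H1), with error $O(\ell^{-1-c})\le\epsilon_n$.

Hypothesis (H3) is trivial if $\alpha_*^{-\delta}\ge\ell$, since $1/\Gamma_n\le C\ell^{2/3}$. Otherwise all pieces are larger than $n\ell^{-1/\delta}$. Take $m'\lll n\ell^{-1/\delta}$ and define $\mathcal K_k'$ using $\mathsf A_{m'}$ in place of $\mathsf A$. Applying the scalar case of Proposition 6 to each piece in turn gives
$$\mathcal K_k'=\Gamma^{(m')}\zeta_n\overline{\hat T_1}\hat T_2+O(\ell^{-10})\quad\text{in }\mathbb L^2.$$
Here $\zeta_n$ is the characteristic function of $e_1-e_2$ given $\mathsf A_{m'}$, after decoupling. Next,
$$|\mathcal K_k'-\mathcal K_k|^2\le(\mathcal K_0'-\mathcal K_0)\mathcal K_0'.$$
By (20) and the previous display, its mean is at most $C\Gamma^2u\log\ell$. With (21), the left side of (H3) is at most $C(u\log\ell)^{1/2}\le\ell^{-1/5}$.

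### (H2)

In this step, $o(\epsilon_n)$ denotes an arbitrarily small multiple of $\epsilon_n$, obtained by taking first $n_0$ and then $L$ large. Constants in $O^*$ do not depend on $A$ or on later parameters. Lemma 3 now applies with $N=n$.

Let $F$ be the square of the first coordinate of $X_1-X_2$, and put $\sigma^2=\bar v_n\sqrt{\pi n/2}$. By (D2), the definition of $\bar v_n$, (H2) and Lemma 3, with constants $C_A$,
$$\langle E_{\mathbf n}F\rangle_n=\sigma^2(1+O(n^{-1/2})),\qquad E_{\mathbf n}F=\sigma^2(\sqrt{\alpha_1}+\sqrt{\alpha_2}+O(\eta_n)).$$
We claim that, outside a set of triples of probability $O(\ell^{-10})$,
$$E_{\mathbf n}[1_{\mathsf A}F]=\Gamma_n\big(E_{\mathbf n}F+O(\ell^{-1/3}\sigma^2)\big),\tag{29}$$
and that
$$\langle E_{\mathbf n}[1_{\mathsf A}F]\rangle_n=\Gamma_n\sigma^2\big(1-(\tfrac72-6\log2)\kappa_n+o(\epsilon_n)\big).\tag{30}$$

For $n\le N_0$, Hölder and (H4) give $E[1_{\mathsf A^c}F]\le CL^{-3}\sigma^2$, which proves both claims.

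For $n>N_0$, take $m$ as in Section 5.2 and discard triples with $n_*<n\ell^{-20}$. Lemma 7(a) and (H4) give
$$E[1_{\mathsf A_m}F]=\Gamma^{(m)}EF+O(\ell^{-5}\sigma^2).$$
Then (20) and Hölder give (29).

Hölder, (H4) and (24) also give $\langle E[1_{\mathsf A_m\setminus\mathsf A}F^2]\rangle_n\le C\Gamma\kappa\ell^{c/4}\sigma^4$. Subtract (24) at $Q=\ell^{-c/2}$ from (24) at $Q=0$, with $h$ along the first axis. Taylor's formula yields
$$\langle E[1_{\mathsf A_m\setminus\mathsf A}F]\rangle_n=\Gamma\kappa\sigma^2\big(-\sqrt{2/\pi}\,\Theta_n'(0)+O(\ell^{-c/4})\big).$$
Together with (27) and (28), this proves (30).

Set $V(0,0,n)=0$, and otherwise define $V$ by
$$\prod_aw_{n_a}e^{-n_a\mu_n}=(2\pi\Gamma_n)^{-3/2}\,V(\mathbf n)\prod_a(n_a\vee1)^{-1/2}.$$
Then $V\le C_A$. Since $\omega(0,0,n)=1/n$, identity (1) gives
$$e^{r_n+9\kappa_n/2}=(1+O^*(n^{-1/2}))\frac{\langle VP(\mathsf A)\rangle_n}{\Gamma_n},\qquad\frac{v_n}{\bar v_n}=\frac{n-1}n\,\frac{\langle VE[1_{\mathsf A}F]\rangle_n}{\sigma^2\langle VP(\mathsf A)\rangle_n}.\tag{31}$$
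Degenerate triples contribute $o(\epsilon_n)$ after division by $\Gamma_n$, or by $\Gamma_n\sigma^2$. For the others, put $\tilde\phi_i=\phi_i-i\mu_n$. Summing (H1) dyadically, and using Lemma 3 and $\kappa_n\eta_n=o(\epsilon_n)$, gives
$$V=1+\frac32\kappa_n\sum_a(\log\alpha_a+3)+\sum_a\tilde\phi_{n_a}+O^*(\epsilon_n\alpha_*^{-1/4}).\tag{32}$$

By (D2) and the definition of $\mu_n$, the average of $\sum_a\tilde\phi_{n_a}$ is $o(\epsilon_n)$. By (7), the average of its absolute value is $O^*(A\epsilon_n)$. For a Dirichlet vector, the beta integral gives
$$E\sum_a(\log\alpha_a+3)=3,\qquad E\Big[(\sqrt{\alpha_1}+\sqrt{\alpha_2})\sum_a(\log\alpha_a+3)\Big]=6-4\log2.$$
Insert (32) into (31). For the term $1$, use the definition of $\Gamma_n$ and (30). For $V-1$, use (H3) at $k=0$ and (29). We get
$$\frac{\langle VP(\mathsf A)\rangle_n}{\Gamma_n}=1+\frac92\kappa_n+O^*(\epsilon_n),\qquad\frac{\langle VE[1_{\mathsf A}F]\rangle_n}{\Gamma_n\sigma^2}=1+\frac{11}2\kappa_n+O^*(A\epsilon_n).$$
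Hence $r_n=O^*(\epsilon_n)$ and $v_n/\bar v_n=1+\kappa_n+O^*(A\epsilon_n)$. This is (H2) when $A$ is large.

### (H4)

Put $\mathfrak b_q=(q!)^2(B'\xi_n)^q$ and $H_q=E_{\mathbf n}(|Z_1|+|Z_2|+6L)^q$. The reciprocals of the trinomial coefficients of order $q$, excluding the three equal to $1$, sum to $O(1/q)$. Thus (H4) and (D2) give, for $q\ge2$,
$$H_q\le C\mathfrak b_q,\qquad\langle H_q\rangle_n\le C\mathfrak b_q/q,$$
with absolute $C$. Since (10) now holds at $n$, dropping $1_{\mathsf A}$ in (1) gives
$$E_n|x_1-x_2|^q\le C_A\mathfrak b_q/(q\Gamma_n).$$
This suffices for $q\ge C_A/\Gamma_n$. If $n\le N_0$, it therefore covers all $q$ above a constant independent of $B'$.

Suppose $n>N_0$ and $q<C_A/\Gamma_n$. Then $q\le C(\log n)^{2/3}$, so $\mathfrak b_{2q}^{1/2}\le4^q\mathfrak b_q=n^{o(1)}\mathfrak b_q$. Bound $1_{\mathsf A}$ by $1_{\mathsf A_{\sqrt n}}$ and use Lemma 7(a) with $M=n^{0.99}$. Both the error in $1$-norm and the probability of the excluded triples are $O(n^{-0.002})$. Cauchy–Schwarz and (H5) at $n-1$ give
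$$E_n|x_1-x_2|^q\le(C_AB/q+O(n^{-0.0005}))\mathfrak b_q.$$

So (H4) holds for all $q\ge q_0$, where $q_0$ does not depend on $B'$. By (H2), $E_n|x_1-x_2|^2\le C_A\xi_n^2$. Interpolating between the moments of orders $2$ and $q_0$ proves the remaining cases when $B'$ is large.

### (H5)

If $n\le N_0^2$, then $\Gamma_n,g_n\ge1/C_A$, and it suffices to take $B\ge C_A$.

Otherwise put $j=\lceil\sqrt n\,\ell^{100}\rceil\in(N_0,n)$. Estimate (21) at stage $j$, together with (6), gives
$$\Gamma[\sqrt n,j-1]\le2\Gamma_{j-1}\le C_A\Gamma_n.$$
We have proved (H1)–(H4) at $n$, so Proposition 6 is available with $n+1$ in place of $n$. It shows that the laws of the $\sqrt n$-pattern under $P_{j-1}$ and $P_n$ differ by $O(\ell^{-3})$ in total variation. Hence $\Gamma[\sqrt n,n]\le(C_A+1)\Gamma_n$. The argument for $g$ is identical, and (H5) follows for large $B$.

This completes the induction.

## 7. Proof of Theorem 1

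Since $\sum_k\epsilon_{2^k}<\infty$, (8) gives $\kappa_n^{-1}\sim\frac92\log n$, and the quantities (9) have positive finite limits. Thus $\Gamma_n(\log n)^{2/3}$ and $v_n(\log n)^{-2/9}$ have positive finite limits.

The sequence $\mu_n$ converges to some $\mu$, and (7) gives $\phi_n-n\mu\to0$. By (5),
$$n^2t_n|\Omega|^{1-n}=w_n\sim(2\pi n\Gamma_n)^{-1/2}e^{\mu n}.$$
This proves the formula for $t_n$, with $\lambda=|\Omega|e^\mu$. The formula for $R_n$ follows from $R_n^2=4v_n\sqrt{\pi n/2}$. The formula for $\chi(p)=\sum_{n\ge1}w_np^{n-1}$ follows from the Abelian theorem for power series with regularly varying coefficients [11, XIII.5].

For the scaling limit, put $\varsigma_n^2=v_n\sqrt n$. For $k_1+\dots+k_r=0$, define
$$\Psi_n(k_1,\dots,k_r)=E_n\exp\Big(i\sum_lk_l\cdot x_l/\varsigma_n\Big).$$
By Lemma 4, $\Psi_n(k,-k)\to\Phi(|k|^2/2)$.

For $r\ge3$, decompose at the first three marks. By (10) and (H3), the event $\alpha_*<1/\ell$ has probability tending to zero. On its complement, the proof of (H3), applied with a phase on each piece, gives
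$$E\Big[1_{\mathsf A}\prod_ae^{ih_a\cdot(e_a-b_a)}\,\Big|\,T_1,T_2,T_3\Big]=\Gamma_n\Big(\prod_a\overline{\hat T_a(h_a)}+o(1)\Big)$$
in $\mathbb L^2$, for $h_a=O(1/\varsigma_n)$. The pieces may therefore be treated as independent. By induction on $r$, $\Psi_n$ converges, and its limit satisfies
$$\Psi(k_1,\dots,k_r)=E\sum_{S_1,S_2,S_3}\prod_{a=1}^3\alpha_a^{|S_a|-1}\,\Psi\Big((\alpha_a^{1/4}k_l)_{l\in S_a},\,-\alpha_a^{1/4}\sum_{l\in S_a}k_l\Big).$$
Here $\alpha$ is Dirichlet, and the sum runs over partitions of $\{1,\dots,r\}$ with $a\in S_a$. Each factor has fewer than $r$ arguments, so the case $r=2$ determines all the limits.

A uniform labelled tree embedded by independent random-walk steps obeys (1) without the indicator $1_{\mathsf A}$ and with $w_n=n^n/n!$. It therefore has the same limits. Its rescaled mass measure converges to ISE [2, 5]. Hence all moment measures of our random probability measure converge to those of ISE. Convergence of the mean measures gives tightness, and the moment measures identify the limit. ∎

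## References

1. M. Albenque, C. Goldschmidt, The Brownian continuum random tree as the unique solution to a fixed point equation, *Electron. Commun. Probab.* 20 (2015).
2. D. Aldous, Tree-based models for random distribution of mass, *J. Stat. Phys.* 73 (1993).
3. D. Aldous, Recursive self-similarity for random trees, random triangulations and Brownian excursion, *Ann. Probab.* 22 (1994).
4. R. Bauerschmidt, D. Brydges, G. Slade, Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk, *Comm. Math. Phys.* 337 (2015).
5. C. Borgs, J. Chayes, R. van der Hofstad, G. Slade, Mean-field lattice trees, *Ann. Comb.* 3 (1999).
6. A. Bovier, J. Fröhlich, U. Glaus, Branched polymers and dimensional reduction, in *Critical Phenomena, Random Systems, Gauge Theories*, North-Holland, 1986.
7. E. Derbez, G. Slade, The scaling limit of lattice trees in high dimensions, *Comm. Math. Phys.* 193 (1998).
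8. H. Duminil-Copin, A. Markar, R. Panis, G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.
9. C. von Ferber, D. Foster, H.-P. Hsu, R. Kenna, Scaling behaviour of lattice animals at the upper critical dimension, *Eur. Phys. J. B* 83 (2011).
10. R. Fitzner, R. van der Hofstad, NoBLE for lattice trees and lattice animals, *J. Stat. Phys.* 185 (2021).
11. W. Feller, *An Introduction to Probability Theory and Its Applications*, vol. II, Wiley, 1971.
12. T. Hara, G. Slade, On the upper critical dimension of lattice trees and lattice animals, *J. Stat. Phys.* 59 (1990).
13. T. Hara, G. Slade, The number and size of branched polymers in high dimensions, *J. Stat. Phys.* 67 (1992).
14. R. van der Hofstad, G. Slade, A generalised inductive approach to the lace expansion, *Probab. Theory Related Fields* 122 (2002).
15. T. Hutchcroft, Critical long-range percolation III: The upper critical dimension, preprint, 2025.
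16. E. J. Janse van Rensburg, On the number of trees in $\mathbb Z^d$, *J. Phys. A* 25 (1992).
17. N. Kawamoto, A. Sakai, Spread-out limit of the critical points for lattice trees and lattice animals in dimensions $d>8$, *Combin. Probab. Comput.* 33 (2024).
18. T. Lubensky, J. Isaacson, Statistics of lattice animals and dilute branched polymers, *Phys. Rev. A* 20 (1979).
19. N. Madras, A rigorous bound on the critical exponent for the number of lattice trees, animals, and polygons, *J. Stat. Phys.* 78 (1995).
20. A. Meir, J. W. Moon, The distance between points in random trees, *J. Combin. Theory* 8 (1970).
21. G. Parisi, N. Sourlas, Critical behavior of branched polymers and the Lee–Yang edge singularity, *Phys. Rev. Lett.* 46 (1981).
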